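\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,lmodern}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Pcm}{\mathcal P_2^{\mathrm{cm}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
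\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{On the cooling state of the aggregation equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The aggregation equation with potential $|v|^\alpha/\alpha$ describes the cooling of a granular gas, with $\alpha=3$ for hard spheres. In dimension $d\ge2$ and for $2<\alpha<4$, densities are expected to approach a uniform spherical shell after rescaling, although other self-similar solutions accumulate at this shell. We prove such convergence without radial symmetry. For $\alpha=3$ it holds for every even density of finite kinetic energy, in every dimension. For $d+\alpha\ge5$ it holds for an open and dense set of densities, which includes all densities near the shell. In large dimension it holds for every density of finite kinetic energy. The proof compares two facts: a slowly moving density cannot be stretched exponentially along hypersurfaces, whereas competing self-similar profiles do stretch it.
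\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of the aggregation equation
\begin{equation}\label{eq:agg}
 \partial_tf_t=\nabla_v\cdot\bigl(f_t\,\nabla W*f_t\bigr),\qquad W(v):=\frac{|v|^\alpha}{\alpha},\qquad v\in\R^d,
\end{equation}
for $d\ge2$ and $2<\alpha<4$. The unknown is the velocity distribution of a spatially homogeneous granular gas, and $\alpha=3$ corresponds to hard-sphere collisions. The one-dimensional model goes back to \cite{BCP}; its extensions are studied in \cite{CMV,LT,Tos}. Esposito, Gvalani, Schlichting, and Schmidtchen \cite{EGSS} identified the one-dimensional equation as a gradient flow of the kinetic energy, and they name higher dimensions and other kernels as directions for further work.

Every solution of \eqref{eq:agg} cools down to a Dirac mass. The finer question is whether it does so with a universal profile, the \emph{homogeneous cooling state}. For $d=1$ and $\alpha=3$, Benedetto, Caglioti, and Pulvirenti \cite{BCP} proved that rescaled densities converge to two equal Dirac masses; see \cite{CV} for how slow this convergence is. The one-dimensional theory uses the ordering of the real line.

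For $d\ge2$ the candidate profile is the uniform measure on a sphere. Its attraction of radial solutions was observed and studied in \cite{BCL,HB,BCLR}. Sun, Uminsky, and Bertozzi \cite{SUB} found that it is linearly stable for $2<\alpha<4$ and unstable for $\alpha>4$. Davies, Lim, and McCann \cite{DLM}, building on \cite{Lop,CS}, showed that it is the unique minimiser of the rescaled energy and is Lyapunov stable. They also point out that it is \emph{not} asymptotically stable among measures, because discrete rings are self-similar too, and that the lack of a spectral gap makes non-radial perturbations delicate (see also \cite{vBM}). To our knowledge, convergence of non-radial densities has remained open, even for data close to the shell. Recent convergence theorems for related Wasserstein gradient flows \cite{CCCF,LR} concern limits that are densities, whereas the limit here is singular.

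The rest of this introduction fixes the notation (Section~\ref{ss:notation}), passes to self-similar variables (Section~\ref{ss:scaling}), explains formally why the shell is selected (Section~\ref{ss:formal}), and describes the results (Section~\ref{ss:results}).

\subsection{Notation and preliminaries}\label{ss:notation}
We set $\gamma:=\alpha-2\in(0,2)$. The space $\Pcm$ consists of the probability measures on $\R^d$ with finite second moment and zero mean, and it carries the Wasserstein distance $d_2$. The zero mean is only a choice of frame. A \emph{density} is an absolutely continuous element of $\Pcm$. A measure is \emph{even} if it is invariant under $x\mapsto-x$, and $\bar\mu$ is the average of $\mu$ over all rotations. We write
\[
 \Sigma_\mu:=\int x\otimes x\dd\mu,\qquad m_2(\mu):=\tr\Sigma_\mu,\qquad M_\beta(\mu):=\iint|x-y|^\beta\dd\mu(x)\dd\mu(y),
\]
so that $M_2=2m_2$. The closed centred ball of radius $\rho$ is $B_\rho$, and $B:=B_1$. The measures in $\Pcm$ supported in $B$ form a compact set $\cK$. Matrices carry the operator norm, and $\lambda_{\max}$ is the largest eigenvalue.

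We use two classical facts, see \cite{BCR,Lop,DLM}. Let $h$ be a compactly supported signed measure of zero mass. Then
\begin{equation}\label{eq:negdef}
 \iint|x-y|^\beta\dd h(x)\dd h(y)\le0\qquad\text{for }0<\beta<2 .
\end{equation}
If $h$ also has zero mean, then, for a constant $c=c(d,\alpha)>0$,
\begin{equation}\label{eq:norm}
 \|h\|^2:=\iint|x-y|^\alpha\dd h(x)\dd h(y)=c\int|\hat h(\xi)|^2|\xi|^{-d-\alpha}\dd\xi .
\end{equation}
Thus $\|\cdot\|$ is a rotation-invariant Hilbert norm on such measures.

\subsection{Decay of the kinetic energy \& self-similar variables}\label{ss:scaling}
The kinetic energy $\cE=m_2/2$ decays according to $\frac{\mathrm d}{\mathrm dt}\cE(f_t)=-\frac12M_\alpha(f_t)$. Moreover, $f_t$ is supported in the ball of radius $(\gamma t)^{-1/\gamma}$, see Proposition~\ref{prop:cauchy}. We therefore put
\[
 \tau:=\gamma^{-1}\log(\gamma t),\qquad x:=e^\tau v,
\]
and let $\mu_\tau\in\cK$ be the image of $f_t$ under $v\mapsto x$. Note that $\mu_0$ corresponds to $t=1/\gamma$. The rescaled solution satisfies
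\begin{equation}\label{eq:resc}
 \partial_\tau\mu_\tau=\nabla\cdot(\mu_\tau\nabla V_{\mu_\tau}),\qquad V_\mu(x):=W*\mu(x)-\tfrac12|x|^2,
\end{equation}
and it dissipates the energy
\[
 \cF(\mu):=\tfrac1{2\alpha}M_\alpha(\mu)-\tfrac14M_2(\mu).
\]
The functions $V_\mu$, $\nabla V_\mu$, and $\nabla^2V_\mu$ are jointly continuous in $(\mu,x)\in\cK\times B$. A \emph{critical point} of $V_\mu$ is a zero of $\nabla V_\mu$ in $B$.

\begin{defn}[Steady states]
A measure $\mu\in\cK$ is a \emph{steady state} if $\nabla V_\mu=0$ on $\supp\mu$.
\end{defn}

Steady states are the profiles of self-similar solutions of \eqref{eq:agg}. Integrating $Px\cdot\nabla V_\mu(x)$ against $\mu$, for an orthogonal projection $P$, gives
\begin{equation}\label{eq:virial}
 \iint|x-y|^\gamma|P(x-y)|^2\dd\mu\dd\mu=\iint|P(x-y)|^2\dd\mu\dd\mu .
\end{equation}
Taking $P=I$ and using Jensen's inequality, we find that steady states satisfy
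\begin{equation}\label{eq:virial2}
 M_\alpha=M_2\le1,\qquad \cF=-\tfrac{\gamma}{2\alpha}m_2 .
\end{equation}
The uniform probability measure on a centred sphere is a steady state exactly when $M_\alpha=M_2$. This singles out the \emph{shell} $\sigma$, whose radius $R=R(d,\alpha)\le1/\sqrt2$ is given by
\[
 R^\gamma=\frac{\sqrt\pi\;\Gamma(\frac\alpha2+d-1)}{2^{\alpha+d-3}\,\Gamma(\frac d2)\,\Gamma(\frac{\alpha+d-1}2)} .
\]
For instance, $R(2,3)=3\pi/16$ and $R(3,3)=5/8$. There are many other steady states, such as shells of lower dimension, regular polygons of suitable size, and all centred probability measures on the vertices of a regular simplex with unit edges.

\subsection{Formal selection of the shell}\label{ss:formal}
At late times, the characteristics of \eqref{eq:resc} move slowly and stay near critical points of $V_{\mu_\tau}$. Suppose that $\lambda_{\max}(\nabla^2V_{\mu_\tau})$ is simple there. Then the solution is flattened onto thin sheets orthogonal to the corresponding eigenvector. The area of these sheets contracts at the rate $G_{\mu_\tau}$, where
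\begin{equation}\label{eq:T}
 G_\mu:=\Delta V_\mu-\lambda_{\max}(\nabla^2V_\mu),\qquad \cT(\mu):=\int G_\mu\dd\mu .
\end{equation}
If $\cT(\mu_\tau)$ stayed negative, the sheets would gain area exponentially fast. Slow characteristics cannot fold them often enough to keep them in the unit ball. It therefore suffices to show that $\cT<0$ at the steady states that compete with $\sigma$. The argument never requires knowing in advance that $\mu_\tau$ has a limit.

\subsection{Outline and results}\label{ss:results}
We say that $f_0$ is \emph{attracted to the shell} if $d_2(\mu_\tau,\sigma)\to0$ as $\tau\to\infty$. We prove the following.
\begin{enumerate}
\item If $\alpha=3$, then every even density is attracted to the shell, in every dimension $d\ge2$ (Theorem~\ref{thm:even}). This includes all anisotropic Maxwellians.
\item If $d\ge d_0(\alpha)$, then every density is attracted to the shell (Theorem~\ref{thm:high}).
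\item If $d+\alpha\ge5$, then there is an open and dense set $\cO\subset\Pcm$, containing $\sigma$ and its dilates, such that every density in $\cO$ is attracted to the shell (Theorem~\ref{thm:generic}). This covers all $\alpha\in(2,4)$ when $d\ge3$, and $\alpha=3$ in all dimensions.
\end{enumerate}
No regularity, positivity, or entropy bound is imposed on the density. In each case we obtain Haff's law with its exact constant (Corollary~\ref{cor:haff}). We do not prove that \emph{every} density is attracted in low dimensions; Remark~\ref{rem:limits} explains the obstacle.

Section~\ref{sec:steady} studies steady states. Its main results are an upper bound for $\cT$ (Proposition~\ref{prop:T}) and a description of the critical points of even steady states (Lemmas~\ref{lem:origin} and~\ref{lem:simple}). Section~\ref{sec:cooling} makes the area argument rigorous and proves the theorems. The density of $\cO$ comes from a result on finitely many particles (Theorem~\ref{thm:particles}).

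\section{The rescaled flow and its steady states}\label{sec:steady}

\subsection{Solutions and their limit sets}
The following proposition is essentially standard. We prove it in the appendix.

\begin{prop}[Cauchy problem]\label{prop:cauchy}
For compactly supported data, \eqref{eq:agg} has a unique global solution transported by its characteristics. The map $f_0\mapsto f_t$ does not increase $d_2$, and so it extends uniquely to $\Pcm$. For $t>0$, the measure $f_t$ is supported in the ball of radius $(\gamma t)^{-1/\gamma}$. If $f_0$ is even, or is a density, then so is $f_t$.
\end{prop}

We abbreviate $V_\tau:=V_{\mu_\tau}$. Let $X_\tau$ be the flow of $-\nabla V_\tau$ with $X_0=\mathrm{id}$, so that $\mu_\tau=(X_\tau)_\#\mu_0$. If $|x|=1$, Jensen's inequality gives $x\cdot\nabla W*\mu_\tau(x)\ge\int(1-x\cdot y)^{1+\gamma}\dd\mu_\tau(y)\ge1$. Hence, for $\tau\geq 0$, the map $X_\tau$ is a $C^1$ diffeomorphism of $B$ onto a subset of $B$. We denote by $\Omega\subset\cK$ the non-empty compact set of limit points of $\mu_\tau$ as $\tau\to\infty$.

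\begin{lem}[Limit set]\label{lem:omega}
The set $\Omega$ consists of steady states, and $\cF$ and $m_2$ are constant on it. For $\mu_0$-a.e.\ $x$ we have $\nabla V_\tau(X_\tau(x))\to0$. For every $L>0$ we have $\sup_{0\le s\le L}d_2(\mu_{\tau+s},\mu_\tau)\to0$.
\end{lem}
\begin{proof}
We have $\frac{\mathrm d}{\mathrm d\tau}\cF(\mu_\tau)=-\int|\dot X_\tau|^2\dd\mu_0$, and $\cF$ is bounded on $\cK$. So $\cF(\mu_\tau)$ converges, and $\int_0^\infty|\dot X_\tau(x)|^2\dd\tau<\infty$ for $\mu_0$-a.e.\ $x$. Since $\nabla^2W$ is locally bounded, $\tau\mapsto\dot X_\tau(x)$ is Lipschitz, and hence it tends to zero for these $x$. By dominated convergence, $\int|\nabla V_\tau|^2\dd\mu_\tau\to0$. This gives the last claim and shows that limit points are steady. Finally, $m_2$ is constant on $\Omega$ by \eqref{eq:virial2}.
\end{proof}

\subsection{The shell and its properties}
For a radial $\mu\in\cK$ we write $\nabla V_\mu(x)=\omega_\mu(|x|)\,x$. The next lemma is essentially contained in \cite{BCLR,DLM}, and the rotation argument in part (d) is due to Carrillo and Shu \cite{CS}. We include the short proof.

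\begin{lem}[Properties of the shell]\label{lem:shell}\mbox{}
\begin{enumerate}
\item For radial $\mu\in\cK$, the function $\omega_\mu$ is strictly increasing on $[0,\infty)$.
\item For compactly supported $\mu\in\Pcm$, we have $\cF(\mu)\ge\cF(\sigma)+\frac1{2\alpha}\|\mu-\sigma\|^2$.
\item We have $R\,\omega_\sigma'(R)=\frac\gamma2\cdot\frac{d+\gamma-2}{d+\gamma-1}$.
\item If $\mu$ is a steady state with $\nabla^2V_\mu\ge0$ on $\supp\mu$, then $\mu=\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The radial function $\phi:=\Delta W*\mu=(d+\gamma)|\cdot|^\gamma*\mu$ is strictly subharmonic, because $d+\gamma>2$. So it increases strictly with $|x|$. By the divergence theorem, $1+\omega_\mu(|x|)=\int_0^1\lambda^{d-1}\phi(\lambda x)\dd\lambda$.

(b) For centred measures,
\begin{equation}\label{eq:expand}
 \cF(\mu)-\cF(\nu)=\int V_\nu\dd(\mu-\nu)+\tfrac1{2\alpha}\|\mu-\nu\|^2 .
\end{equation}
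By (a), $V_\sigma$ attains its minimum on $\supp\sigma$, and the claim follows.

(c) For $x,y\in\supp\sigma$ we have $(x-y)\cdot x=|x-y|^2/2$. Since $M_\alpha(\sigma)=2R^2$, this gives $\partial_r^2V_\sigma=M_\gamma(\sigma)+\gamma/2-1$ on the shell. There $\partial_rV_\sigma=0$, so also $R\omega_\sigma'(R)=\partial_r^2V_\sigma=\Delta V_\sigma=(d+\gamma)M_\gamma(\sigma)-d$. Now eliminate $M_\gamma(\sigma)$.

(d) Let $\mu^s$ be the image of $\mu$ under $e^{sJ}$, with $J$ antisymmetric. Then $\cF(\mu^s)=\cF(\mu)$, so \eqref{eq:expand} and Taylor's formula give
\[
 \tfrac1{2\alpha}\|\mu^s-\mu\|^2=-\tfrac{s^2}2\int Jx\cdot\nabla^2V_\mu\,Jx\dd\mu+o(s^2)\le o(s^2).
\]
Hence $\|\mu^s-\mu\|\le n\|\mu^{s/n}-\mu\|\to0$, and $\mu$ is radial. If $0\in\supp\mu$, then $\omega_\mu(0)\ge0$, and (a) forces $\mu=\delta_0$. But $\omega_{\delta_0}(0)=-1$. So, by (a), $\mu$ lives on a single sphere, and $\mu=\sigma$.
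\end{proof}

\subsection{The tangential inequality}
Let $r=|x|$, let $\Delta_S$ be the Laplacian on the unit sphere, and set
\[
 \cL:=r^{-2}\bigl(\Delta_S+d\,r\partial_r\bigr)=\Delta-\partial_r^2+r^{-1}\partial_r .
\]
At a non-zero critical point, $G_\mu\le\Delta V_\mu-\partial_r^2V_\mu=\cL V_\mu$. Any coefficient in front of $r\partial_r$ would give this bound. We take the coefficient $d$ because $\cL$ then annihilates harmonic quadratic polynomials, which is needed in the next lemma.

\begin{lem}[A Rellich-type inequality]\label{lem:rellich}
Let $h$ be a signed measure with compact support in $\R^d\setminus\{0\}$ and $\bar h=0$, and let $U:=W*h$. Then
\[
 \int\cL U\dd h\le\nabla U(0)\cdot\int\frac{x}{|x|^2}\dd h(x).
\]
\end{lem}
\begin{proof}
Both sides are quadratic forms in $h$ whose kernels are continuous away from the origin. By radial mollification and truncation, we may assume that $h$ is a finite sum of terms $g(r)Y(x/r)$. Here $g\in C_c^\infty(0,\infty)$, and $Y$ runs through an orthonormal basis of real spherical harmonics of degrees $\ell\ge1$. For one such term, the Funk--Hecke formula shows that $U$, $\cL U$, and $\nabla U(0)\cdot x$ are radial multiples of the same $Y$. The last of these vanishes unless $\ell=1$. Cross terms therefore vanish, and we may assume $h=gY$.

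\medskip\noindent\emph{Step 1.} Let $\phi:=\Delta U=(d+\gamma)|\cdot|^\gamma*h$, let $D:=r\partial_r$, and let $n:=\ell+d-2\ge1$. Then
\[
 (D-\ell)(D+n)U=r^2\phi,\qquad r^2\cL U=(c_\ell+d)(D-\ell)U-c_\ell(D+n)U,
\]
where $c_\ell:=\ell(\ell-2)/(\ell+n)$. Note that $c_1=-1/d$, $c_2=0$, and $c_\ell>0$ for $\ell\ge3$. Integrating the first equation along rays gives
\begin{align*}
 (D-\ell)U&=r^2\int_0^1\lambda^{n+1}\phi(\lambda x)\dd\lambda&&\text{for }\ell\ge1,\\
 (D+n)U&=d\,\nabla U(0)\cdot x+r^2\int_0^1\phi(\lambda x)\dd\lambda&&\text{for }\ell=1,\\
 (D+n)U&=-r^2\int_1^\infty\lambda^{1-\ell}\phi(\lambda x)\dd\lambda&&\text{for }\ell\ge3.
\end{align*}
In the last line we used that $h$ has zero mass. This gives $|U|+|DU|=O(r^{\alpha-1})=o(r^\ell)$ and $\phi=O(r^{\gamma-1})$ at infinity. Consequently, $\cL U-r^{-2}\nabla U(0)\cdot x$ is a linear combination, with non-negative coefficients, of the $\lambda$-integrals displayed above. It remains to show that each of them has a non-positive integral against $h$.

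\medskip\noindent\emph{Step 2.} Define
\[
 \chi(s):=-\iint\bigl|e^{s/2}x-e^{-s/2}y\bigr|^\gamma\dd h(x)\dd h(y),
\]
so that $\int\phi(\lambda x)\dd h(x)=-(d+\gamma)\lambda^{\gamma/2}\chi(\log\lambda)$. Let $h_s$ be $e^{-\gamma s/2}$ times the image of $h$ under $x\mapsto e^sx$. Then $\chi(s-s')=-\iint|x-y|^\gamma\dd h_s\dd h_{s'}$. By \eqref{eq:negdef}, $\chi$ is positive definite, even, and bounded. Hence, for $a>0$,
\[
 \int_0^\infty e^{-as}\chi(s)\dd s=a\int_0^\infty\!\!\int_0^\infty e^{-a(s+s')}\chi(s-s')\dd s\dd s'\ge0 .
\]
After the substitution $s=|\log\lambda|$, the three integrals of Step 1 take this form, up to the factor $-(d+\gamma)$. The respective values of $a$ are $n+2+\gamma/2$, $1+\gamma/2$, and $\ell-2-\gamma/2$. The last one is positive because $\ell\ge3$ and $\gamma<2$.
\end{proof}

\begin{prop}[Tangential inequality]\label{prop:T}
Let $\mu$ be a steady state with $0\notin\supp\mu$, and let $\omega:=\omega_{\bar\mu}$. Then
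\begin{equation}\label{eq:Tbound}
 \cT(\mu)\le-\frac d{m_2}\Bigl(\frac12\|\mu-\bar\mu\|^2+\Cov_\mu\bigl(r^2,\omega(r)\bigr)\Bigr)-\int r^\gamma x\dd\mu\cdot\int r^{-2}x\dd\mu .
\end{equation}
In particular, $\cT(\mu)<0$ if $\mu$ is also even and $\mu\ne\sigma$.
\end{prop}
\begin{proof}
Let $h:=\mu-\bar\mu$ and $U:=W*h$, so that $V_\mu=V_{\bar\mu}+U$. We have $\cL V_{\bar\mu}=d\,\omega$, and both $\cL U$ and $x\cdot\nabla U$ have zero spherical means. Thus
\[
 \cT(\mu)\le\int\cL V_\mu\dd\mu=d\int\omega\dd\mu+\int\cL U\dd h .
\]
In the same way,
\[
 0=\int x\cdot\nabla V_\mu\dd\mu=\int r^2\omega\dd\mu+\frac12\|h\|^2=m_2\int\omega\dd\mu+\Cov_\mu(r^2,\omega)+\frac12\|h\|^2 .
\]
Since $\nabla U(0)=-\int r^\gamma x\dd\mu$, Lemma~\ref{lem:rellich} gives \eqref{eq:Tbound}. For even $\mu$ the last term of \eqref{eq:Tbound} vanishes. By Lemma~\ref{lem:shell}(a), the covariance is positive unless $r$ is constant on $\supp\mu$. If $r$ is constant and $\mu=\bar\mu$, then $\mu=\sigma$.
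\end{proof}

\subsection{Critical points of even steady states}
The area argument needs the following structure.

\begin{defn}[Split steady states]
Let $\rho\in(0,1)$. A steady state $\mu$ is \emph{$\rho$-split} if the following three conditions hold: $\nabla^2V_\mu$ is negative definite on $B_\rho$; there is no critical point with $|x|=\rho$; and the largest eigenvalue of $\nabla^2V_\mu$ is simple at every critical point with $|x|>\rho$.
\end{defn}

In this subsection $\alpha=3$. For $x,y\in\R^d$ we put
\[
 p:=\tfrac12\bigl(|x+y|+|x-y|\bigr),\qquad q:=\tfrac12\bigl(|x+y|-|x-y|\bigr).
\]
Then $pq=x\cdot y$, $p^2+q^2=|x|^2+|y|^2$, and $|q|\le\min(|x|,|y|)\le\max(|x|,|y|)\le p$. For even $\mu$, averaging over $\pm y$ gives
\begin{equation}\label{eq:pq}
 \nabla W*\mu(x)=\int(px+qy)\dd\mu(y).
\end{equation}
Moreover, with $z=x-y$,
\begin{equation}\label{eq:hess}
 \nabla^2W*\mu(x)=aI+A,\qquad a:=\int p\dd\mu(y),\qquad A:=\int\frac{z\otimes z}{|z|}\dd\mu(y),
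\end{equation}
and $\tr A=a$. Quotients such as $z\otimes z/|z|$ are set to zero where the denominator vanishes.

\begin{lem}[The origin repels]\label{lem:origin}
Let $\alpha=3$, and let $\mu$ be an even steady state with $m_2>1/4$. Then $\nabla^2V_\mu(0)$ is negative definite.
\end{lem}
\begin{proof}
Since the axes are arbitrary, it suffices to show that
\[
 S:=\partial_1^2W*\mu(0)=\int\Bigl(|y|+\frac{y_1^2}{|y|}\Bigr)\dd\mu<1 .
\]
Let $\Sigma_{11}:=\int x_1^2\dd\mu$. If $\Sigma_{11}=0$, then $S\le\sqrt{m_2}<1$. So assume $\Sigma_{11}>0$.

For a signed measure $h$ of zero mass with even part $h^e$, we have $\iint p\dd h\dd h=\iint|x-y|\dd h^e\dd h^e\le0$ by \eqref{eq:negdef}. By Schoenberg's theorem \cite[Theorem 3.2.2]{BCR}, the kernel $e^{-sp}$ is therefore positive definite for every $s>0$. Since $1/p=\int_0^\infty e^{-sp}\dd s$, it follows that $\iint x_1x_jy_1y_j\,p^{-1}\dd\mu\dd\mu\ge0$ for each $j$. Now use $\nabla W*\mu(x)=x$ on $\supp\mu$, together with \eqref{eq:pq} and $q=x\cdot y/p$:
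\[
 \Sigma_{11}=\iint\Bigl(px_1^2+\frac{(x\cdot y)\,x_1y_1}{p}\Bigr)\dd\mu\dd\mu\ge\iint x_1^2\Bigl(p+\frac{y_1^2}p\Bigr)\dd\mu\dd\mu\ge\Sigma_{11}S .
\]
The last step holds because $p\ge|y|$, and $t\mapsto t+y_1^2/t$ increases strictly for $t\ge|y_1|$. Thus $S\le1$.

Suppose $S=1$. Then $p=|y|$ for all $x,y\in\supp\mu$ with $x_1\ne0$, that is, $x$ lies on the segment $[-y,y]$. Such a $y$ also has $y_1\ne0$, so we may exchange $x$ and $y$ and obtain $y=\pm x$. Hence $\mu=\frac12(\delta_x+\delta_{-x})$. By \eqref{eq:virial2}, $|x|=1/2$, which contradicts $m_2>1/4$.
\end{proof}

\begin{lem}[Simplicity of the largest eigenvalue]\label{lem:simple}
Let $\alpha=3$, and let $\mu$ be an even steady state with $m_2\ge1/4$. At every critical point $x\ne0$, the largest eigenvalue of $\nabla^2V_\mu(x)$ is simple.
\end{lem}
\begin{proof}
Write $r=|x|$, $e=x/r$, and $m=\sqrt{m_2}\in[1/2,1/\sqrt2]$. Single integrals below are with respect to $\mu(\mathrm dy)$. Suppose that the largest eigenvalue of $A$ in \eqref{eq:hess} is not simple. Then its eigenspace contains a unit vector $u\perp e$, and $u\cdot Au\ge e\cdot Ae$. Let $P$ be the orthogonal projection onto the plane spanned by $e$ and $u$, and let $A^\perp:=\tr((I-P)A)\ge0$. Since $\tr A=a$,
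\begin{equation}\label{eq:contra}
 2\,e\cdot Ae+A^\perp\le a .
\end{equation}
We bound both terms on the left from below. Put $k:=q^2/r^2\in[0,1]$. By \eqref{eq:pq}, the equation $e\cdot\nabla V_\mu(x)=0$ reads
\begin{equation}\label{eq:crit}
 \int p(1+k)=1,\qquad\text{so that}\qquad b:=\int pk=1-a\ge0 .
\end{equation}

\medskip\noindent\emph{Step 1: $p\le1$ for $y\in\supp\mu$.} By the Cauchy--Schwarz inequality and \eqref{eq:contra},
\[
 r^2=\Bigl(\int z\cdot e\Bigr)^2\le a\;e\cdot Ae\le a^2/2 .
\]
If $|y|\le r$, this gives $p^2\le2r^2\le1$. Let $|y|>r$, and set $\Phi(s):=\int\sqrt{s^2+|y'|^2}\dd\mu(y')$, so that $a\le\Phi(r)$. In \eqref{eq:crit} we have $p^2(1+k)^2\ge p^2+q^2$, whence $\Phi\le1$ at the modulus of any non-zero critical point. This applies to $y$. By Jensen's inequality,
\[
 1\ge\Phi(|y|)^2\ge|y|^2-r^2+\Phi(r)^2\ge|y|^2+r^2\ge p^2 .
\]

\medskip\noindent\emph{Step 2: the term $A^\perp$.} Let $\nu:=P_\#\mu$, regarded as a measure on $\R^2$. By \eqref{eq:virial}, $M_3(\nu)\le M_2(\nu)$, so that $\cF(\nu)\le-m_2(\nu)/6$. Lemma~\ref{lem:shell}(b) in dimension two then gives $m_2(\nu)\le(3\pi/16)^2<0.35$. Averaging over $\pm y$ and using Step 1, we find
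\[
 A^\perp\ge\int\frac{|y-Py|^2}{p}\ge m_2-m_2(\nu)\ge m^2-0.35 .
\]

\medskip\noindent\emph{Step 3: the term $e\cdot Ae$.} Since $y\cdot e=pq/r$, averaging over $\pm y$ turns the integrand of $e\cdot Ae$ into
\[
 \frac12\sum_\pm\frac{(r\pm pq/r)^2}{p\pm q}=pk+\frac{p\,r^2(1-k)^2}{p^2-q^2}\ge pk+\frac{r^2(1-k)^2}{p} .
\]
For $y=\pm x$ the two outer expressions both equal $r$. With $\bar k:=\int k$, the Cauchy--Schwarz inequality gives
\[
 e\cdot Ae\ge b+r^2(1-\bar k)^2/a .
\]
Next, $r^2(1-k)=p^2-|y|^2$, and so
\[
 r^2(1-\bar k)^2=(1-\bar k)\int p^2(1-k)+(1-\bar k)\Bigl(\int p^2k-m^2\Bigr).
\]
By Cauchy--Schwarz again, the first term on the right is at least $(a-b)^2$. If $\bar k>0$, the second is at least
\[
 (1-\bar k)\Bigl(\frac{b^2}{\bar k}-m^2\Bigr)=\frac{b^2}{\bar k}+\bar km^2-b^2-m^2\ge-(m-b)^2 .
\]
If $\bar k=0$, then $b=0$ and the same bound holds. Inserting $b=1-a$, we arrive at
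\[
 e\cdot Ae\ge b+\frac{(a-b)^2-(m-b)^2}{a}=2a-1-2m+\frac{m(2-m)}a .
\]

\medskip\noindent\emph{Step 4.} Steps 2 and 3 give
\[
 2\,e\cdot Ae+A^\perp-a\ge3a+\frac{2m(2-m)}a+m^2-4m-2.35\ge g(m),
\]
where $g(m):=2\sqrt{6m(2-m)}+m^2-4m-2.35$. The function $g$ is concave, because $g''\le2-2\sqrt6$. Furthermore, $g(1/2)=3\sqrt2-4.1>0$, and
\[
 g(1/\sqrt2)=2\sqrt{6\sqrt2-3}-2\sqrt2-1.85>4.684-4.679>0 .
\]
Hence $g(m)>0$, which contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Steady states with nearly radial potential}
Without evenness, the last term in \eqref{eq:Tbound} must be absorbed. Let $V_*\in C^2(B)$ be radial, with $\nabla V_*(x)=\omega_*(|x|)x$. Assume that $\omega_*$ is strictly increasing, and that $\omega_*(R_*)=0$ and $\omega_*'(R_*)>0$ for some $R_*\in(0,1)$.

\begin{lem}[Nearly radial potentials]\label{lem:near}
Let $\eps\in(0,1)$. There are $\rho,\delta>0$, depending on $\omega_*$, $\gamma$, and $\eps$ but not on $d$, such that every steady state $\mu$ with
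\begin{equation}\label{eq:close}
 |\nabla V_\mu-\nabla V_*|+\|\nabla^2V_\mu-\nabla^2V_*\|\le\delta\qquad\text{on }B
\end{equation}
is $\rho$-split. If, in addition, $\mu(B_\rho)=0$, $\mu\ne\sigma$, and
\begin{equation}\label{eq:absorb}
 \gamma R_*^{\gamma-3}\|\Sigma_\mu\|\le(1-\eps)\,d\,\omega_*'(R_*),
\end{equation}
then $\cT(\mu)<0$.
\end{lem}
\begin{proof}
Below, $o(1)$ tends to zero with $\delta$, uniformly in $d$ and $\mu$. The eigenvalues of $\nabla^2V_*$ are $\omega_*+r\omega_*'$, in the radial direction, and $\omega_*$, with multiplicity $d-1$. As $\omega_*(0)<0$, we can fix $\rho<R_*$ such that $\nabla^2V_*<0$ on $B_\rho$. A critical point of $V_\mu$ with $r\ge\rho$ has $r=R_*+o(1)$. At such a point, the two largest eigenvalues of $\nabla^2V_\mu$ differ by $R_*\omega_*'(R_*)+o(1)$. Thus $\mu$ is $\rho$-split for small $\delta$.

Now let $\mu(B_\rho)=0$, so that $r=R_*+o(1)$ on $\supp\mu$. Averaging \eqref{eq:close} over rotations shows that $\omega_{\bar\mu}'=\omega_*'+o(1)$ on $[\rho,1]$. Hence
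\[
 \frac d{m_2}\Cov_\mu(r^2,\omega_{\bar\mu})=(1+o(1))\,\frac{2d\,\omega_*'(R_*)}{R_*}\Var_\mu(r).
\]
Since $\mu$ is centred, $|\int\psi(r)x\dd\mu|^2\le\|\Sigma_\mu\|\Var_\mu(\psi(r))$ for every bounded $\psi$. Therefore
\[
 \Bigl|\int r^\gamma x\dd\mu\cdot\int r^{-2}x\dd\mu\Bigr|\le(1+o(1))\,2\gamma R_*^{\gamma-4}\|\Sigma_\mu\|\Var_\mu(r).
\]
By \eqref{eq:Tbound} and \eqref{eq:absorb}, $\cT(\mu)<0$ for small $\delta$, unless $\Var_\mu(r)=0$ and $\mu=\bar\mu$. In that case $\mu=\sigma$.
\end{proof}

\section{The shell as the cooling state}\label{sec:cooling}

\subsection{Growth of volume and area along characteristics}
We now use absolute continuity to constrain $\Omega$. The first constraint comes from volume, in the spirit of the fattening instability of \cite{BCLR}.

\begin{lem}[Growth of volume]\label{lem:volume}
If $f_0$ is a density, then $M_\gamma(\mu)\ge d/(d+\gamma)$ for some $\mu\in\Omega$. Consequently, $M_2\ge(d/(d+\gamma))^{2/\gamma}$ on all of $\Omega$. If $\alpha=3$, then $m_2>1/4$ on $\Omega$.
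\end{lem}
\begin{proof}
We have $\det DX_\tau=\exp(-\int_0^\tau\Delta V_s(X_s)\dd s)$ and $\int_B\det DX_\tau\dd x\le|B|$. For every $\eps>0$, the series $\sum_ne^{-\eps n}\det DX_n$ therefore converges almost everywhere in $B$. So
\[
 \liminf_{n\to\infty}\frac1n\int_0^n\Delta V_s(X_s)\dd s\ge0
\]
almost everywhere, and hence $\mu_0$-almost everywhere. The integrand is bounded, so we may integrate against $\mu_0$ and apply Fatou's lemma. This yields $\mu\in\Omega$ with $0\le\int\Delta V_\mu\dd\mu=(d+\gamma)M_\gamma(\mu)-d$. The bound on $M_2$ follows from Jensen's inequality, since $M_2$ is constant on $\Omega$.

Let $\alpha=3$. For $d\ge3$ we get $m_2\ge9/32>1/4$. For $d=2$, note that a measure on $\R$ with quantile function $Q$ satisfies $M_1=2\int_0^1(2s-1)Q(s)\dd s\le2\sqrt{\Var/3}$. In the plane, $|z|$ is $\pi/2$ times the average of $|z\cdot u|$ over unit vectors $u$. Hence $2/3\le M_1(\mu)\le\pi\sqrt{m_2/6}$, that is, $m_2\ge8/(3\pi^2)>1/4$.
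\end{proof}

The second constraint comes from area. Its proof adapts the covering argument in Ma\~n\'e's proof of Pesin's entropy formula \cite{Man}. Slow motion plays the role of zero entropy.

\begin{prop}[Growth of area]\label{prop:area}
Let $f_0$ be a density. Assume that, for some $\rho$, every $\mu\in\Omega$ is $\rho$-split. Then $\mu(B_\rho)=0$ for all $\mu\in\Omega$, and $\cT(\mu)\ge0$ for some $\mu\in\Omega$.
\end{prop}
\begin{proof}
\emph{Step 1: characteristics leave $B_\rho$.} By Lemma~\ref{lem:omega}, for $\mu_0$-a.e.\ $x$, the pair $(\mu_\tau,X_\tau(x))$ accumulates only on the compact set
\[
 Z:=\{(\mu,y)\in\Omega\times B:\nabla V_\mu(y)=0\}.
\]
This set avoids $|y|=\rho$. So $X_\tau(x)$ eventually stays inside $B_\rho$ or eventually stays outside it. By compactness, $\nabla^2V_\tau\le-cI$ on $B_\rho$ for some $c>0$ and all large $\tau$. Two distinct characteristics in $B_\rho$ then separate exponentially, so at most one remains there forever. Hence $\mu_0$-a.e.\ characteristic eventually stays outside. It follows that $\mu_\tau(B_\rho)\to0$. A measure in $\Omega$ thus gives no mass to the interior of $B_\rho$. It gives none to the boundary either, since the boundary contains no critical point.

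Let $2\kappa>0$ be the minimum, over $(\mu,y)\in Z$ with $|y|\ge\rho$, of the gap between the two largest eigenvalues of $\nabla^2V_\mu(y)$. Along $\mu_0$-a.e.\ characteristic, this gap is eventually at least $\kappa$. We shall prove that
\begin{equation}\label{eq:lyap}
 \liminf_{\tau\to\infty}\frac1\tau\int_0^\tau G_{\mu_s}(X_s(x))\dd s\ge0\qquad\text{for $\mu_0$-a.e.\ }x.
\end{equation}
Since $G$ is bounded and $\cT$ is continuous on $\cK$, Fatou's lemma then gives $\max_\Omega\cT\ge0$.

\medskip\noindent\emph{Step 2: itineraries.} Fix $\eps>0$, and let $\Lambda$ bound $\|\nabla^2V_\mu\|$ on $\cK\times B$. Choose $\theta\in(0,1/2]$, $\eta>0$, and $L>0$, in this order, with
\[
 4\Lambda\theta^2\le\eps,\qquad\eta\le\min(\kappa\theta/8,\eps/4),\qquad L\ge2/\kappa,\qquad3^d\le e^{\eps L}.
\]
Choose $\delta>0$ so that $\|\nabla^2V_\mu(y)-\nabla^2V_\nu(y')\|\le\eta$ whenever $d_2(\mu,\nu)\le\delta$ and $|y-y'|\le(1+\sqrt d)\delta$. Finally, let $T$ be so large that $d_2(\mu_{\tau+s},\mu_\tau)\le\delta$ for all $\tau\ge T$ and $s\in[0,L]$.

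For $x\in B$, let $x_\tau$ be the characteristic with $x_T=x$. Let $E_T$ be the closed set of those $x$ such that, for all $\tau\ge T$, we have $|\dot x_\tau|\le\delta/L$ and the gap of $\nabla^2V_\tau(x_\tau)$ is at least $\kappa$. By Step 1, $\mu_T(E_T)\to1$ as $T\to\infty$.

Put $\tau_j:=T+jL$, and partition $\R^d$ into half-open cubes of side $\delta$. The \emph{itinerary} of $x\in E_T$ is the list of the cubes containing $x_{\tau_0},\dots,x_{\tau_n}$. Consecutive cubes are equal or adjacent. So there are at most $C_\delta3^{dn}\le C_\delta e^{\eps nL}$ itineraries.

Let $E\subset E_T$ be the set of points with one given itinerary, and fix $x^0\in E$. Let $H_j:=\nabla^2V_{\tau_j}(x^0_{\tau_j})$, with largest eigenvalue $\lambda_j$ and corresponding unit eigenvector $e_j$. For $\tau\in[\tau_j,\tau_{j+1}]$, the matrix $\nabla^2V_\tau$ is within $\eta$ of $H_j$ on the convex hull of $\{x_\tau:x\in E\}$. In particular, $\|H_{j+1}-H_j\|\le\eta$.

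\medskip\noindent\emph{Step 3: invariant cones.} Let $Y_\tau\ne0$ be either the difference $x_\tau-x'_\tau$ of two characteristics starting in $E$, or a solution of the linearised equation along one of them. On $[\tau_j,\tau_{j+1}]$ it satisfies $|\dot Y+H_jY|\le\eta|Y|$. With $\hat Y:=Y/|Y|$ and $\xi:=|e_j\cdot\hat Y|$, we get, for almost every $\tau$,
\[
 \dot\xi\le-\xi\,(\lambda_j-\hat Y\cdot H_j\hat Y)+\eta\le-\kappa\xi(1-\xi^2)+\eta .
\]
The right-hand side is at most $-\kappa\theta/4$ when $\theta/2\le\xi\le\theta$. So, if $\xi\le\theta$ at time $\tau_j$, then $\xi\le\theta$ on the whole interval, and $\xi\le\theta/2$ at time $\tau_{j+1}$.

Moreover, $|(H_j-\lambda_j)e_{j+1}|\le2\eta$. The component of $e_{j+1}$ orthogonal to $e_j$ therefore has length at most $2\eta/\kappa\le\theta/4$, and $|e_{j+1}\cdot\hat Y|\le\theta$ at time $\tau_{j+1}$. By induction, if $Y_T\perp e_0$, then
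\begin{equation}\label{eq:cone}
 |e_j\cdot Y_\tau|\le\theta|Y_\tau|\qquad\text{for }\tau\in[\tau_j,\tau_{j+1}]\cap[T,\tau_n],\quad 0\le j\le n.
\end{equation}

\medskip\noindent\emph{Step 4: the area formula.} Let $\Pi$ be an affine hyperplane orthogonal to $e_0$. For $x\in\Pi\cap B$, let $\Psi(x)$ be the orthogonal projection of $x_{\tau_n}$ onto $e_n^\perp$. The map $\Psi$ is $C^1$ and takes values in the unit ball of $e_n^\perp$. By \eqref{eq:cone} for differences, it is injective on $\Pi\cap E$.

Let $x\in\Pi\cap E$, and let $N_\tau$ be the unit normal at $x_\tau$ to the transported hypersurface. By \eqref{eq:cone} for tangent vectors, $(N_\tau\cdot e_j)^2\ge1-\theta^2$ on $[\tau_j,\tau_{j+1}]$. The area element $J_\tau$ of the hypersurface thus satisfies
\[
 \frac{\mathrm d}{\mathrm d\tau}\log J_\tau=-\Delta V_\tau+N_\tau\cdot\nabla^2V_\tau N_\tau\ge-G_{\mu_\tau}(x_\tau)-2\eta-2\Lambda\theta^2\ge-G_{\mu_\tau}(x_\tau)-\eps .
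\]
The final projection multiplies the area element by $|N_{\tau_n}\cdot e_n|\ge1/2$. By the area formula,
\[
 \int_{\Pi\cap E}\exp\Bigl(-\int_T^{\tau_n}G_{\mu_s}(x_s)\dd s\Bigr)\dd\mathcal H^{d-1}(x)\le C_d\,e^{\eps nL}.
\]
Integrating over the parallel hyperplanes that meet $B$, and summing over the itineraries, we obtain
\[
 \int_{E_T}\exp\Bigl(-\int_T^{\tau_n}G_{\mu_s}(x_s)\dd s\Bigr)\dd x\le C\,e^{2\eps nL},
\]
with $C$ independent of $n$. Multiply by $e^{-3\eps nL}$ and sum over $n$. The resulting series converges for Lebesgue-a.e.\ $x\in E_T$, and hence for $\mu_T$-a.e.\ $x\in E_T$. For these characteristics, the lower limit in \eqref{eq:lyap} is at least $-3\eps$. Letting $T\to\infty$ and then $\eps\to0$ proves \eqref{eq:lyap}.
\end{proof}

\begin{cor}[Convergence criterion]\label{cor:crit}
In the setting of Proposition~\ref{prop:area}, assume that $\cT(\mu)<0$ for every $\mu\in\Omega\setminus\{\sigma\}$ with $\mu(B_\rho)=0$. Then $f_0$ is attracted to the shell.
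\end{cor}
\begin{proof}
Proposition~\ref{prop:area} gives $\sigma\in\Omega$. Since $\cF$ is constant on $\Omega$, Lemma~\ref{lem:shell}(b) gives $\Omega=\{\sigma\}$.
\end{proof}

\subsection{Convergence for large data}

\begin{thm}[Even densities are attracted to the shell]\label{thm:even}
Let $\alpha=3$ and $d\ge2$. Every even density $f_0\in\Pcm$ is attracted to the shell.
\end{thm}
\begin{proof}
By Lemmas~\ref{lem:omega} and~\ref{lem:volume}, $\Omega$ is a compact set of even steady states with $m_2>1/4$. By Lemma~\ref{lem:origin} and compactness, there is $\rho>0$ such that $\nabla^2V_\mu<0$ on $B_\rho$ for all $\mu\in\Omega$. The origin is a critical point by evenness, and it is the only one in $B_\rho$ by strict concavity. Lemma~\ref{lem:simple} now shows that every $\mu\in\Omega$ is $\rho$-split. We conclude by Proposition~\ref{prop:T} and Corollary~\ref{cor:crit}.
\end{proof}

\begin{thm}[All densities are attracted in large dimension]\label{thm:high}
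For every $\alpha\in(2,4)$ there is $d_0(\alpha)$ such that, for $d\ge d_0(\alpha)$, every density $f_0\in\Pcm$ is attracted to the shell.
\end{thm}
\begin{proof}
Here $o(1)$ tends to zero as $d\to\infty$, uniformly in $f_0$ and $\mu\in\Omega$. By Lemma~\ref{lem:volume} and \eqref{eq:virial2}, $M_2(\mu)=1-o(1)$. On $[0,2]$, the function $t^\alpha/\alpha-t^2/2+\gamma/(2\alpha)$ is bounded below by $c_\alpha(t^2-1)^2$, with $c_\alpha>0$. Taking $t=|x-y|$ and integrating, we get
\[
 o(1)=\iint\bigl(|x-y|^2-1\bigr)^2\dd\mu\dd\mu=2\int\bigl(|y|^2-\tfrac12\bigr)^2\dd\mu+2\bigl(m_2-\tfrac12\bigr)^2+4\tr\Sigma_\mu^2 .
\]
In particular, $\|\Sigma_\mu\|=o(1)$. Let $x\in B$, let $u$ be a unit vector, and let $z=x-y$. It follows that
\[
 |z|^2=|x|^2+\tfrac12+o(1),\qquad z\cdot u=x\cdot u+o(1)\qquad\text{in }L^2(\mu(\mathrm dy)),
\]
uniformly in $x$ and $u$.

The first and second derivatives of $W*\mu$ in the direction $u$ are the integrals of $t^\gamma s$ and $t^\gamma+\gamma t^{\gamma-2}s^2$, evaluated at $(t,s)=(|z|,z\cdot u)$. These two functions are uniformly continuous on $\{|s|\le t\le2\}$. Therefore \eqref{eq:close} holds with $\delta=o(1)$ for
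\[
 V_*(x):=\tfrac1\alpha\bigl(|x|^2+\tfrac12\bigr)^{\alpha/2}-\tfrac12|x|^2,\qquad\omega_*(r)=\bigl(r^2+\tfrac12\bigr)^{\gamma/2}-1,\qquad R_*=\tfrac1{\sqrt2}.
\]
The profile $\omega_*$ does not depend on $d$, and \eqref{eq:absorb} holds with $\eps=1/2$ for large $d$. We conclude by Lemma~\ref{lem:near} and Corollary~\ref{cor:crit}.
\end{proof}

\subsection{Stability and genericity by particle approximation}
We first show that the shell attracts every density whose energy becomes nearly minimal.

\begin{prop}[Asymptotic stability]\label{prop:local}
Let $d+\alpha\ge5$. There is $\delta_0>0$ such that a density $f_0$ is attracted to the shell whenever $\cF(\mu_\tau)<\cF(\sigma)+\delta_0$ for some $\tau$.
\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:near} with $V_*=V_\sigma$ and $R_*=R$. Since $d+\gamma\ge3$ and $d\ge2$, Lemma~\ref{lem:shell}(c) gives
\[
 d\,\omega_\sigma'(R)\ge\frac{d\gamma}{4R}\ge\frac{\gamma}{dR},\qquad\text{whereas}\qquad\gamma R^{\gamma-3}\|\Sigma_\sigma\|=R^\gamma\frac{\gamma}{dR}.
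\]
Choose $\eps>0$ with $R^\gamma<1-\eps$. Then \eqref{eq:close} and \eqref{eq:absorb} hold for all $\mu$ in a neighbourhood of $\sigma$ in $\cK$. By Lemma~\ref{lem:shell}(b) and compactness, this neighbourhood contains $\{\cF\le\cF(\sigma)+\delta_0\}$ for small $\delta_0$. As $\cF(\mu_\tau)$ is non-increasing, it also contains $\Omega$, and Corollary~\ref{cor:crit} applies.
\end{proof}

To show that most data reach this energy level, we turn to empirical measures. We use two results on finite-dimensional dynamics.
\begin{itemize}
\item Bounded gradient trajectories of a $C^1$ function that is definable in an o-minimal structure have finite length, and hence converge \cite{Kur}. Real powers are definable in such a structure \cite{Wil}.
\item Let $g:\R^n\to\R^n$ be $C^1$ with $\det Dg\ne0$ everywhere. The points whose iterates converge to a fixed point at which $Dg$ has an eigenvalue of modulus greater than one form a Lebesgue null set \cite[Theorem 2]{Lee}.
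\end{itemize}

\begin{thm}[Cooling of finitely many particles]\label{thm:particles}
Let $d\ge2$, $2<\alpha<4$, and $\eps>0$. There is $N_0$ such that the following holds for all $N\ge N_0$ and almost every $(v_1,\dots,v_N)$ with $\sum_iv_i=0$. The rescaled solution with $f_0=\frac1N\sum_i\delta_{v_i}$ converges to a steady state $\mu$ with $d_2(\mu,\sigma)<\eps$.
\end{thm}
\begin{proof}
Let $w:=W-\frac12|\cdot|^2$. The atoms of $\mu_\tau$ follow the gradient flow of the $C^2$ function $F_N:=\frac1N\sum_{i<j}w(x_i-x_j)$ on the subspace $\{\sum_ix_i=0\}$, where $F_N$ is coercive. By the first result above, they converge to a critical point $(x_1,\dots,x_N)$ of $F_N$. Its empirical measure $\mu$ is a steady state.

The map from $(v_i)$ to the atoms of $\mu_0$ is a local $C^1$ diffeomorphism. By the second result, applied to the time-one map, the Hessian of $F_N$ at the limit is non-negative on the subspace for almost every $(v_i)$. By translation invariance, it is then non-negative on all of $(\R^d)^N$. Since $\nabla^2w(0)=-I$, its $i$-th diagonal block is
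\[
 \frac1N\sum_{j\ne i}\nabla^2w(x_i-x_j)=\nabla^2V_\mu(x_i)+\frac1NI .
\]
Thus $\nabla^2V_\mu\ge-I/N$ on $\supp\mu$. Any limit point of such measures as $N\to\infty$ is a steady state with non-negative Hessian on its support. By Lemma~\ref{lem:shell}(d), it equals $\sigma$. The claim follows from the compactness of $\cK$.
\end{proof}

\begin{thm}[The basin of attraction is open and dense]\label{thm:generic}
Let $d\ge2$, $2<\alpha<4$, and $d+\alpha\ge5$. There is an open and dense set $\cO\subset\Pcm$, containing the uniform measure on every centred sphere of positive radius, such that every density in $\cO$ is attracted to the shell. Conversely, every datum attracted to the shell belongs to $\cO$.
\end{thm}
\begin{proof}
With $\delta_0$ from Proposition~\ref{prop:local}, set
\[
 \cO:=\{f_0\in\Pcm:\cF(\mu_\tau)<\cF(\sigma)+\delta_0\text{ for some }\tau\}.
\]
Densities in $\cO$ are attracted to the shell, and the converse statement is clear. The set $\cO$ is open, because $f_0\mapsto\mu_\tau$ is continuous from $\Pcm$ to $\cK$ for each $\tau$. A uniform measure on a centred sphere generates a time translate of the self-similar shell solution, so it lies in $\cO$. By Theorem~\ref{thm:particles}, $\cO$ contains almost every centred empirical measure with $N$ atoms, for all large $N$. These measures are dense in $\Pcm$.
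\end{proof}

Since densities are dense in $\Pcm$, those attracted to the shell form an open and dense subset of all densities. We return to the kinetic energy.

\begin{cor}[Sharp Haff's law]\label{cor:haff}
Every solution satisfies $\cE(f_t)\le\frac12R^2(\gamma t)^{-2/\gamma}$. For the densities in Theorems~\ref{thm:even}, \ref{thm:high}, and~\ref{thm:generic}, the temperature tensor becomes isotropic and this bound is asymptotically attained:
\[
 \lim_{t\to\infty}(\gamma t)^{2/\gamma}\int v\otimes v\dd f_t(v)=\frac{R^2}d\,I .
\]
In particular, $t^2\cE(f_t)\to25/128$ when $d=\alpha=3$.
\end{cor}
\begin{proof}
Let $t>0$ and $f_t\ne\delta_0$. Apply Lemma~\ref{lem:shell}(b) to the dilate of $f_t$ for which $M_\alpha=M_2$. This gives $M_\alpha(f_t)\ge2R^{-\gamma}m_2(f_t)^{\alpha/2}$. Since $\frac{\mathrm d}{\mathrm dt}m_2=-M_\alpha$, integration gives the upper bound. The limit is the statement $\Sigma_{\mu_\tau}\to\Sigma_\sigma$.
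\end{proof}

\begin{rem}[Scope of the results]\label{rem:limits}
Absolute continuity cannot be dropped. Indeed, Theorem~\ref{thm:particles} provides atomic steady states arbitrarily close to $\sigma$. For $\alpha>4$ the shell is linearly unstable \cite{SUB}.

We leave open whether every density is attracted to the shell when $d<d_0(\alpha)$. By Theorem~\ref{thm:generic}, the exceptions are nowhere dense if $d+\alpha\ge5$. The obstacle is that Lemma~\ref{lem:origin} has no direct analogue without symmetry. For example, let $d=2$ and $\alpha=3$, and place the masses $\frac37,\frac27,\frac27$ at the vertices of a unit equilateral triangle. This is a steady state, and the Hessian at its heavy vertex has eigenvalues $0$ and $-\frac27$. Near such states, a slow characteristic might pass between the inner and outer critical points, so that Step 1 of the proof of Proposition~\ref{prop:area} is not available.
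\end{rem}

\section*{Appendix}

\subsection*{Proof of Proposition~\ref{prop:cauchy}}
Let $f_0$ be compactly supported, with arbitrary mean $b$. Since $W\in C^2$, Picard iteration gives a unique local solution $f_t=(\Phi_t)_\#f_0$, where $\Phi_t$ is the flow of $-\nabla W*f_t$. The mean is conserved.

Let $\varrho(t)$ be the largest distance from $b$ to a point of $\supp f_t$, and let $v=b+\varrho e$ be such a point, with $|e|=1$. Then $(v-v_*)\cdot e\ge0$ for all $v_*\in\supp f_t$. By Jensen's inequality,
\[
 e\cdot\nabla W*f_t(v)\ge\int\bigl((v-v_*)\cdot e\bigr)^{1+\gamma}\dd f_t(v_*)\ge\varrho^{1+\gamma}.
\]
Thus $\dot\varrho\le-\varrho^{1+\gamma}$ almost everywhere. The solution is therefore global, and $\varrho(t)\le(\gamma t)^{-1/\gamma}$.

Next, take two solutions and an optimal coupling $\pi$ of their initial data. Let $z=\Phi_t(v)-\Phi_t(v_*)$ and $z'=\Phi_t'(v')-\Phi_t'(v_*')$. By the convexity of $W$,
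\[
 \frac{\mathrm d}{\mathrm dt}\int|\Phi_t(v)-\Phi'_t(v')|^2\dd\pi=-\iint(z-z')\cdot\bigl(\nabla W(z)-\nabla W(z')\bigr)\dd\pi\dd\pi\le0 .
\]
So $d_2$ does not increase, and the semigroup extends to $\Pcm$. The support bound and evenness pass to the limit. By the semigroup property, the extended solution is transported by characteristics for $t>0$.

It remains to treat absolute continuity. For compactly supported data, let $s^2$ be the variance of $f_0$, so that $\int_0^\infty M_\alpha(f_t)\dd t\le s^2$. By convexity,
\[
 (v-b)\cdot\nabla W*f_t(v)\ge-W*f_t(b)\ge-M_\alpha(f_t)/\alpha .
\]
Hence $|\Phi_t(v)-b|^2\le|v-b|^2+s^2$. We also have $\Delta W*f_t(v)\le(d+\gamma)(|v-b|^2+s^2)^{\gamma/2}$. It follows that $\det D\Phi_t\ge e^{-Ct}$ on $B_L$, where $C$ depends only on $d$, $\gamma$, $L$, and upper bounds for $|b|$ and $s$.

Now let $f_0$ be a density. Approximate it by its normalised restrictions $f_0^n$ to $B_n$, with flows $\Phi^n_t$. Let $g_L$ be the restriction of $f_0$ to $\{|v|\le L,\ f_0\le L\}$. For $n\ge L$, the measure $f_t^n$ dominates $(\Phi_t^n)_\#g_L$, whose density is at most $Le^{Ct}$, uniformly in $n$. In the limit $n\to\infty$, the singular part of $f_t$ therefore has mass at most $1-\int g_L$. This tends to zero as $L\to\infty$. \qed

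\begin{thebibliography}{99}

\bibitem{BCLR} D.~Balagu\'e, J.~A. Carrillo, T.~Laurent, and G.~Raoul. Nonlocal interactions by repulsive-attractive potentials: radial ins/stability. \emph{Phys. D}, 260:5--25, 2013.

\bibitem{BCP} D.~Benedetto, E.~Caglioti, and M.~Pulvirenti. A kinetic equation for granular media. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.}, 31:615--641, 1997.

\bibitem{BCR} C.~Berg, J.~P.~R. Christensen, and P.~Ressel. \emph{Harmonic Analysis on Semigroups}. Springer, 1984.

\bibitem{BCL} A.~L. Bertozzi, J.~A. Carrillo, and T.~Laurent. Blow-up in multidimensional aggregation equations with mildly singular interaction kernels. \emph{Nonlinearity}, 22:683--710, 2009.

\bibitem{CV} E.~Caglioti and C.~Villani. Homogeneous cooling states are not always good approximations to granular flows. \emph{Arch. Ration. Mech. Anal.}, 163:329--343, 2002.

\bibitem{CMV} J.~A. Carrillo, R.~J. McCann, and C.~Villani. Kinetic equilibration rates for granular media and related equations: entropy dissipation and mass transportation estimates. \emph{Rev. Mat. Iberoamericana}, 19:971--1018, 2003.

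\bibitem{CS} J.~A. Carrillo and R.~Shu. From radial symmetry to fractal behavior of aggregation equilibria for repulsive-attractive potentials. arXiv:2107.05079.

\bibitem{CCCF} L.~Chizat, M.~Colombo, R.~Colombo, and X.~Fern\'andez-Real. Quantitative convergence of Wasserstein gradient flows of kernel mean discrepancies. arXiv:2603.01977.

\bibitem{DLM} C.~Davies, T.~Lim, and R.~J. McCann. Classifying minimum energy states for interacting particles: spherical shells. arXiv:2107.11718.

\bibitem{EGSS} A.~Esposito, R.~S. Gvalani, A.~Schlichting, and M.~Schmidtchen. On a novel gradient flow structure for the aggregation equation. arXiv:2112.08317.

\bibitem{HB} Y.~Huang and A.~L. Bertozzi. Self-similar blowup solutions to an aggregation equation in $\R^n$. \emph{SIAM J. Appl. Math.}, 70:2582--2603, 2010.

\bibitem{Kur} K.~Kurdyka. On gradients of functions definable in o-minimal structures. \emph{Ann. Inst. Fourier}, 48:769--783, 1998.

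\bibitem{Lee} J.~D. Lee, I.~Panageas, G.~Piliouras, M.~Simchowitz, M.~I. Jordan, and B.~Recht. First-order methods almost always avoid strict saddle points. \emph{Math. Program.}, 176:311--337, 2019.

\bibitem{LT} H.~Li and G.~Toscani. Long-time asymptotics of kinetic models of granular flows. \emph{Arch. Ration. Mech. Anal.}, 172:407--428, 2004.

\bibitem{LR} Z.~Lin and P.~Rigollet. Sharp convergence of Wasserstein gradient flows for spectrally nonnegative interaction energies. arXiv:2609.27008.

\bibitem{Lop} O.~Lopes. Uniqueness and radial symmetry of minimizers for a nonlocal variational problem. \emph{Commun. Pure Appl. Anal.}, 18:2265--2282, 2019.

\bibitem{Man} R.~Ma\~n\'e. A proof of Pesin's formula. \emph{Ergodic Theory Dynam. Systems}, 1:95--102, 1981.

\bibitem{SUB} H.~Sun, D.~Uminsky, and A.~L. Bertozzi. Stability and clustering of self-similar solutions of aggregation equations. \emph{J. Math. Phys.}, 53:115610, 2012.

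\bibitem{Tos} G.~Toscani. Kinetic and hydrodynamic models of nearly elastic granular flows. \emph{Monatsh. Math.}, 142:179--192, 2004.

\bibitem{vBM} J.~H. von Brecht and S.~G. McCalla. Nonlinear stability through algebraically decaying point spectrum: applications to nonlocal interaction equations. \emph{SIAM J. Math. Anal.}, 46:3727--3760, 2014.

\bibitem{Wil} A.~J. Wilkie. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. \emph{J. Amer. Math. Soc.}, 9:1051--1094, 1996.

\end{thebibliography}

\end{document}
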